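# A p-adic Riemann–Hilbert correspondence for open varieties, and its convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth proper rigid space over a complete algebraically closed extension of $\mathbb Q_p$, with a strict normal crossings divisor. Given a deformation and an exponential, we prove that $\mathbb B^+_{\rm dR}$-local systems on the pro-Kummer-étale site are equivalent to integrable logarithmic $t$-connections, compatibly with tensor products and cohomology. No smallness, integral model or Galois action is assumed. The equivalence also holds over the analytic germ of the Fargues–Fontaine curve at $\infty$. Modulo $t$, it is a logarithmic $p$-adic Simpson correspondence in every dimension. As a consequence, every $p$-adic representation of the geometric fundamental group of a smooth $p$-adic variety gives a regular flat connection over $B_{\rm dR}$ with the same cohomology.

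## 1. Introduction

### 1.1. Statements

Let $C$ be a complete algebraically closed extension of $\mathbb Q_p$, and let $\mathfrak m\subset\mathcal O_C$ be the maximal ideal. Fix a compatible system of roots of unity, and hence Fontaine's element $t=\log[\epsilon]$. Fix also an *exponential*: a continuous homomorphism $\operatorname{Exp}:C\to1+\mathfrak m$ that splits the logarithm.

Let $X$ be a smooth proper rigid space over $C$, and let $D\subset X$ be a strict normal crossings divisor, possibly empty. Write $\nu:X_{\text{prokét}}\to X_{\text{két}}$ for the projection from the pro-Kummer-étale site to the Kummer étale site.

We use coefficient sheaves $\mathbb B_n$ for $n\in\{1,2,\dots,\infty,\dagger\}$.

- For $n\le\infty$, put $\mathbb B_n=\mathbb B_{\rm dR}^+/t^n$, where $t^\infty=0$.
- The sheaf $\mathbb B_\dagger$ consists of germs of analytic functions along the divisor $\infty$ of the relative Fargues–Fontaine curve (§2.2).

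Write $B_n$ for the corresponding rings of $C$. Thus $B_\dagger=\varinjlim\mathcal O(\Delta_m)$, where $\Delta_m$ is the neighbourhood $|t|\le|p|^m$ of $\infty$. Its completion is $B_{\rm dR}^+$.

A *deformation of level $n$* of $(X,D)$ is a smooth qcqs adic space $\mathcal X$, with a relative strict normal crossings divisor, whose fibre at $t=0$ is $(X,D)$. Its base is $B_{n+1}$ if $n$ is finite, and some $\Delta_m$ if $n=\dagger$. For $n=\infty$ it is a compatible system of deformations of finite level. A pair defined over a complete discretely valued subfield with perfect residue field has canonical deformations of every level.

The deformation gives a sheaf of $B_n$-algebras $\mathcal R_n$ on $X_{\text{két}}$. It is $\mathcal O_{\mathcal X}/t^n$, or the sheaf of germs along $X$ if $n=\dagger$. Write $\Omega$ for relative logarithmic differentials. A *$t$-connection* is a finite locally free $\mathcal R_n$-module $E$ with a $B_n$-linear map $\nabla:E\to E\otimes\Omega$ such that
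$$\nabla(fe)=f\nabla e+t\,e\otimes df,\qquad \nabla^2=0.$$
Its de Rham complex is $\mathrm{DR}(E)$. Let $\mathrm{Conn}_n$ be the category of $t$-connections. Let $\mathrm{Loc}_n$ be the category of finite locally free $\mathbb B_n$-modules on $X_{\text{prokét}}$.

**Theorem A.** *Let $n\in\{1,2,\dots,\infty,\dagger\}$. A deformation of level $n$ and an exponential determine an equivalence*
$$\mathbb V:\mathrm{Conn}_n\xrightarrow{\ \sim\ }\mathrm{Loc}_n .$$

1. *It preserves ranks, tensor products and duals, and it is exact in both directions. It commutes with reduction and completion of the coefficients, and with pullback along morphisms of deformed pairs.*
2. *There is a natural isomorphism $R\nu_*\mathbb V(E)\simeq\mathrm{DR}(E)$.*

For $n=1$, this identifies pro-Kummer-étale vector bundles with logarithmic Higgs bundles on $X_{\text{két}}$, that is, with parabolic Higgs bundles having rational weights.

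**Theorem B.** *Let $K/\mathbb Q_p$ be complete and discretely valued with perfect residue field, and let $C=\widehat{\overline K}$. Let $Y$ be any smooth algebraic variety over $K$. An exponential determines a rank-preserving exact tensor functor*
$$\mathrm{RH}:\{\mathbb Q_p\text{-local systems on }Y_C\}\longrightarrow\{\text{regular flat connections on }Y_{B_{\rm dR}}\}.$$
*It is compatible with pullback in $Y$, and there are natural isomorphisms*
$$H^i_{\text{ét}}(Y_C,L)\otimes B_{\rm dR}\simeq H^i_{\rm dR}(Y_{B_{\rm dR}},\mathrm{RH}(L)),$$
$$\operatorname{Hom}(L,L')\otimes B_{\rm dR}\simeq\operatorname{Hom}(\mathrm{RH}(L),\mathrm{RH}(L')).$$

Here $L$ need not descend to any finite extension of $K$.

**Theorem C.** *Let $\mathcal X$ have level $\dagger$, and let $L$ be a $\mathbb Z_p$-local system on $X\setminus D$. The formal $t$-connection attached to $L$ converges: it is the completion of a $t$-connection $E_L$ on $\mathcal X_m=\mathcal X|_{\Delta_m}$ for some $m$. Moreover,*
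$$H^i_{\text{ét}}(X\setminus D,L)\otimes B_\dagger\simeq\varinjlim_m H^i(\mathcal X_{m,\text{két}},\mathrm{DR}(E_L)).$$

At each classical point $y\ne\infty$ of $\Delta_m$, the operator $t(y)^{-1}\nabla$ is an ordinary flat connection over the untilt at $y$. At $\infty$ this analytic family degenerates to a Higgs bundle. It is a $p$-adic analogue of the germ of a preferred twistor section of Deligne and Simpson.

### 1.2. Previous work and what is new

Gao, Min and Wang [GMW1] classify $\mathbb B_{\rm dR}^+$-crystals on $\mathcal O_K$ by connections, with the Riemann–Hilbert correspondence as motivation. Their sequel [GMW2] treats local systems on varieties over $K$, extending [Sch1] and [LZ]; see [DLLZ2] for open varieties. In these arithmetic results the Galois action forces the Higgs field to be nilpotent.

Without a Galois action, the following results are known.

- For $n=1$, Faltings [Fa] treated curves, and Heuer [He] proved the correspondence in all dimensions when $D=\emptyset$. The logarithmic version is stated as an expectation in [CIS].
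- Over $B_{\rm dR}^+$ there are a sheafified correspondence [Yu], a nilpotent one [LMNQ], and a Hitchin-small one for liftable semistable models [LMNQW].
- Bhatt, Heuer, Petrov and Vologodsky have announced a $B_{\rm dR}^+$-deformation of the gerbe-twisted Simpson equivalence of Bhatt and Zhang, for smooth partially proper spaces. It is sketched in [Bh].
- With convergent coefficients, Chen, Liu, Wang, Yu and Zhu [CLWYZ] treat small objects on liftable semistable models. Anschütz, Le Bras, Rodríguez Camargo and Scholze [ALRS] describe all perfect complexes on the relative curve by means of a twistor stack, which gives a twisted correspondence.

For $D=\emptyset$ and $n\le\infty$, Theorem A is an untwisted counterpart of the result announced in [Bh], and we claim no priority for that case. To our knowledge, the following are new:

- the correspondence with boundary and without smallness, already for $n=1$ in dimension at least two;
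- the convergent correspondence without smallness, already for $D=\emptyset$;
- Theorem B for nonproper $Y$, and Theorem C.

The proofs use none of the correspondences listed above. We do not treat moduli stacks or describe the essential image of $\mathrm{RH}$. The radius in Theorem C depends on $L$.

### 1.3. Method

A lift $s$ of a perfectoid point of $X$ to $\mathcal X$ turns $E$ into a $\mathbb B_n$-module $s^*E$. The Taylor series comparing two lifts usually diverges. At each classical point, however, $\operatorname{Exp}$ gives it a canonical value. These values fail to vary analytically only by roots of unity, indexed by the spectral cover. The primitive comparison theorem provides a canonical correction.

We therefore define $\mathbb V(E)$ as a subsheaf of the product of its fibres at classical points. All cocycle conditions are then automatic.

Twisting on the spectral cover by an exponential is due to Faltings and Heuer. The torsor of lifts, and overconvergent functions on it, go back to Abbes and Gros [AGT]. The role of $p$-power torsion in the twist appears in [He] and in the work announced by Heuer, Petrov and Vologodsky.

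## 2. Preliminaries

Until §8, $n$ is finite or $\dagger$, and we omit it from the notation. The case $n=\infty$ follows by passing to inverse limits, since bases lift on affinoids and on affinoid perfectoids.

A bar denotes reduction modulo $t$. A tilde denotes level $n+1$ if $n$ is finite, and has no effect if $n=\dagger$. Thus multiplication by $t$ identifies $\mathbb B$ with $t\widetilde{\mathbb B}$. Write $\widehat B$ for the $t$-adic completion of $B$.

Fix a power $q$ of $p$, divisible by $p^2$, such that $\operatorname{Exp}=\exp$ on $q\mathcal O_C$. It exists by continuity. We may assume that $X$ is connected, of dimension $d$.

### 2.1. Results used

**(F1)** [DLLZ1, §§5.1, 5.3, 5.4] Log affinoid perfectoid objects $S$ form a basis of $X_{\text{prokét}}$ that is stable under fibre products. On such an $S$, vector bundles over $\widehat{\mathcal O}$ are acyclic and correspond to finite projective modules. The functor $\nu^{-1}$ preserves cohomology, and $\widehat{\mathcal O}/p^N\widehat{\mathcal O}^+=\nu^{-1}(\mathcal O/p^N\mathcal O^+)$.

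**(F2)** [DLLZ1, §§4.2, 4.4], [Hu, 2.6.3] A Kummer étale map locally becomes étale after extracting roots of the boundary equations. Let $\pi:Z\to X$ be finite, and give $Z$ the pulled-back log structure. Then $\pi_*$ is exact, and its stalks are the products of the stalks over the fibres. For $\kappa:Z_{\text{két}}\to Z_{\text{ét}}$ and a torsion étale sheaf $\mathcal H$,
$$R^i\kappa_*\kappa^{-1}\mathcal H\simeq\bigoplus_{|I|=i}\mathcal H|_{Z_I},$$
where the $Z_I$ are the preimages of the $i$-fold intersections of components of $D$.

**(F3)** [Sch2, Theorem 3.17] For every proper rigid space $Z/C$, possibly singular, the map
$$H^i(Z_{\text{ét}},\mathbb F_p)\otimes\mathcal O_C/p\to H^i(Z_{\text{ét}},\mathcal O^+/p)$$
is an almost isomorphism.

### 2.2. Families of Banach spaces

Put $P_m=\mathbb Q_p\langle t/p^m\rangle$, taken modulo $t^n$ if $n$ is finite. A *family* is a module $M=\bigcup_m\overline M\widehat\otimes P_m$, where $\overline M$ is a $\mathbb Q_p$-Banach space. A linear or multilinear morphism of families is required to be bounded over some $P_m$.

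Elements and morphisms are therefore series $f=\sum f_kt^k$ whose coefficients grow at most exponentially. Their norms are $|f|_m=\sup_k|f_k|p^{-mk}$. In particular,
$$|f|_m\to|\bar f|,\qquad\text{and}\qquad |f|_m=|\bar f|\ \text{ for }m\gg0\text{ if }\bar f\ne0.\tag{2.1}$$
Applied to multiplication, this shows that a submultiplicative norm modulo $t$ gives submultiplicative norms for $m\gg0$.

**Lemma 2.1.**

(a) *A morphism of families that is invertible modulo $t$ is invertible.*

(b) *If a complex of families is exact modulo $t$ in degrees $\ge i$, then it is exact in those degrees. Every cocycle modulo $t$ in degree $i-1$ lifts to a cocycle.*

*Proof.* Part (a) follows from (2.1) and the geometric series.

For (b), closed subspaces of $\mathbb Q_p$-Banach spaces are complemented. So there are bounded maps $\bar h$ with $\bar d\bar h+\bar h\bar d=1$ in degrees $\ge i$. Lift them to $h$. The chain map $g=dh+hd$ is invertible in these degrees, and every cocycle $x$ there equals $dhg^{-1}x$. If $x$ has degree $i-1$ and $\bar d\bar x=0$, then $x-hg^{-1}dx$ is a cocycle lifting $\bar x$. ∎

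Our rings are families. For finite $n$, choose a continuous linear section of reduction modulo $t$.

For $n=\dagger$, let $N$ be a Banach $P_{m_0}$-module on which $t$ is injective with closed image. Choose a bounded section $\sigma:N/t\to N$, and define a bounded operator $Q$ by $x=\sigma(\bar x)+tQx$. For $m\gg0$, the map $x\mapsto\sum_k\overline{Q^kx}\,t^k$ identifies $N\widehat\otimes_{P_{m_0}}P_m$ with $(N/t)\widehat\otimes P_m$. Its inverse is induced by $\sigma$.

This applies to smooth affinoid algebras over $\Delta_{m_0}$. It also applies to
$$N(S)=\mathbb A_{\inf}(S)[\xi_0/p^2]^\wedge_p[1/p],\qquad \xi_0=\frac{[\epsilon]-1}{[\epsilon^{1/p}]-1}.$$
Indeed, the ring before inverting $p$ reduces modulo $p$ to a polynomial ring in $\xi_0/p^2$. Moreover, $t/\xi_0$ is a unit in $N(S)$, and $N(S)/t=\widehat{\mathcal O}(S)$. We define
$$\mathbb B_\dagger(S)=\varinjlim_mN(S)\widehat\otimes_{P_2}P_m,\qquad \Delta_m=\operatorname{Spa}\big(N(C)\widehat\otimes_{P_2}P_m\big).$$
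Lemma 2.1(b), applied to Čech complexes, shows that $\mathbb B$ is a sheaf and is acyclic on log affinoid perfectoids.

Let $S^\circ$ be the set of $C$-points of $S$ not lying over $D$. Evaluation is injective:
$$\mathbb B(S)\hookrightarrow\prod_{y\in S^\circ}\widehat B.\tag{2.2}$$
Modulo $t$ this holds because these points compute the supremum norm at every finite level of $S$. The general case follows by looking at the leading term in $t$.

### 2.3. Charts and lifts

Qcqs objects of $X_{\text{két}}$, their morphisms and their finite covers lift uniquely to $\mathcal X$, or to its germ along $X$ if $n=\dagger$. For étale maps this is nilpotent invariance, respectively [Sch3, 11.23 and 15.6] applied to $X^\diamond=\varprojlim\mathcal X_m^\diamond$. The Kummer case follows by Galois descent along root covers. This defines $\widetilde{\mathcal R}$ and $\mathcal R$.

A *chart* is an affinoid $U\in X_{\text{két}}$ with functions $T_1,\dots,T_d\in\widetilde{\mathcal R}(U)$ such that:

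- the map $U\to\operatorname{Spa}C\langle T\rangle$ is a composite of rational embeddings and finite étale maps;
- the lifted boundary is $T_1\cdots T_d=0$.

Charts cover every object of $X_{\text{két}}$. Put $R=\mathcal R(U)$ and $\partial_i=T_i\,\partial/\partial T_i$.

Adjoining $k$-th roots gives a chart $(U_k,T^{1/k})$, with ring $R_k$. The limit $U_\infty$ is log affinoid perfectoid and is a $\widehat{\mathbb Z}^d$-torsor over $U$ [DLLZ1, §6.1]. Let $\gamma_1,\dots,\gamma_d$ be the standard generators, and put $R_\infty=\mathbb B(U_\infty)$.

For $S$ over $U_\infty$ and $a\in\mathbb B(S)^d$, there is a unique morphism of families of $\widetilde B$-algebras
$$s_T+a:\widetilde R\to\widetilde{\mathbb B}(S),\qquad T_i\mapsto[T_i^\flat]\exp(ta_i),$$
lifting $\bar R\to\widehat{\mathcal O}(S)$. To see this, present the étale algebra by equations with invertible Jacobian [Hu, 1.7.1] and apply Newton's method. It converges for $m\gg0$ by (2.1).

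We call these morphisms *lifts* of $S$. Uniqueness gives Taylor's formula
$$(s+a)(f)=\sum_k\frac{(ta)^k}{k!}\,s(\partial^kf).\tag{2.3}$$

The notion of lift does not depend on the chart. For a finer chart $(U',T')$, we locally have $T_i=v_i\prod_jT_j'^{\,e_{ij}}$ with $v_i$ a unit. Hence $s_{T'}(T_i)$ is $[T_i^\flat]$ times a unit congruent to $1$ modulo $t$. By (2.3), the lift $s_{T'}+a'$ restricts to $s_T+a$, where
$$a=c+Ja'+tH(a').\tag{2.4}$$
Here $J$ is the invertible logarithmic Jacobian, and $H$ converges on any given ball once $m\gg0$. By the contraction principle, (2.4) is bijective.

Lifts thus form a sheaf $\mathcal L$. Write $\Theta$ for the logarithmic tangent bundle of $X$. For $s'=s+a$, the difference
$$\overline{s'-s}=\sum\bar a_i\partial_i\in\Theta\otimes\widehat{\mathcal O}$$
is independent of the chart.

Finally, $s_T$ gives a decomposition of families
$$R_\infty=\widehat\bigoplus_{\alpha\in(\mathbb Q\cap[0,1))^d}R\,[T^\flat]^\alpha.\tag{2.5}$$
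Modulo $t$ this is the usual decomposition, and Lemma 2.1(a) lifts it. On the summand $\alpha$, the operator $\gamma_i$ is $[\epsilon^{\alpha_i}]\exp(t\partial_i)$.

## 3. The local theory

Let $T^*X$ be the logarithmic cotangent bundle, with tautological form $\xi$. The *spectrum* of a $t$-connection $E$ on $U$ is the support in $T^*U$ of the Higgs bundle $(\bar E,\theta=\bar\nabla)$. It is finite over $U$.

In a chart, write $\xi=\sum\xi_i\,d\log T_i$ and $\nabla=\sum\nabla_i\,d\log T_i$. Suppose $E$ is free and $\sup|\xi_i|<\rho$ on its spectrum, for all $i$. By Cayley–Hamilton, $|\theta_i^N|<\rho^N$ for some $N$. By (2.1) the same holds for $\nabla_i^N$. Thus there is a constant $c$ with
$$|\nabla^k|_m\le c\rho^{|k|}\qquad\text{for all multi-indices }k\text{ and all }m\gg0.\tag{3.1}$$

Call a subspace of $T^*U$ *small* if $\sup|\xi_i|<|q|$ on it for all $i$. Call $E$ small if its spectrum is small. Passing to $U_k$ multiplies the $\xi_i$ by $k$. So every subspace finite over $U$ becomes small on some $U_k$.

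For $E$ small and free, put
$$M(E)=E(U)\otimes_RR_\infty,\qquad \gamma_i=\exp(\nabla_i)\otimes\gamma_i.$$
Write $\mathrm{Kos}(-)$ for the Koszul complex of the operators $\gamma_i-1$.

**Lemma 3.1.** *For $E$ small and free, there are quasi-isomorphisms*
$$\mathrm{DR}(E)(U)\to\mathrm{Kos}(E(U))\to\mathrm{Kos}(M(E)).$$
*The first is $\prod_{i\in I}(e^{\nabla_i}-1)/\nabla_i$ on the component $d\log T_I$. The second is the inclusion.*

*Proof.* The operators $(e^{\nabla_i}-1)/\nabla_i$ are invertible modulo $t$, hence invertible.

Split the complement of $E(U)$ in (2.5) according to the first index $i$ with $\alpha_i\ne0$. On the summand $\alpha$, the operator $\gamma_i-1$ reduces to $\zeta e^{\theta_i}-1$, where $\zeta\neq1$ is a root of unity. We have $|\zeta-1|\ge|p|$, whereas $e^{\theta_i}-1$ has spectral radius less than $|q|$. So the inverses exist and are uniformly bounded. Lemma 2.1(a) shows that the complement has acyclic Koszul complex. ∎

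**Lemma 3.2.** *Let $V$ be a local system on a chart $U$, with $\bar V$ free on $U_\infty$. Then $V$ is free on $U_\infty$, and $R\Gamma(U,V)=\mathrm{Kos}(V(U_\infty))$. Morphisms between two such local systems are the $\gamma$-equivariant linear maps between their sections on $U_\infty$.*

*Proof.* Choose a log affinoid perfectoid cover of $U_\infty$ on which $V$ is free. Its Čech complex is a complex of families, exact modulo $t$ in positive degrees by (F1). By Lemma 2.1, a basis of $\bar V(U_\infty)$ lifts to a basis of $V$.

The Čech complex of $U_\infty\to U$ is now a colimit over $m$ of continuous cochain complexes of Banach representations of $\widehat{\mathbb Z}^d$. These are computed by Koszul complexes. The last assertion is the case of $H^0$ of an internal Hom. ∎

The next argument is the decompletion method of Sen and Faltings.

**Proposition 3.3.** *For every $V\in\mathrm{Loc}$, the space $X$ is covered by charts $U$ such that $V$ is free on $U_\infty$ and $V(U_\infty)\simeq M(E)$ for a small free $E$.*

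*Proof.* The projective module $\bar V(U_\infty)$ is free on a rational cover, and this cover comes from some $U_k$. So we may assume that $V$ is free on $U_\infty$.

Give $\bar R_\infty$ the submultiplicative norm $|\sum r_\alpha T^\alpha|=\sup|r_\alpha|$. Fix $0<\delta<\min(|q|,p^{-3})$. By continuity and (2.1), we can choose $k$, and then $m$, so that the matrices $A_i$ of $g_i=\gamma_i^k$ satisfy $|A_i-1|_m\le\delta$.

By (2.5), $R_\infty=R_k\oplus N$ as equivariant $R_k$-modules. Increase $m$ so that the projections and the $g_i$ have norm at most $1$. As in Lemma 3.1, we may also assume that the Koszul complex of the $g_i-1$ on $N$ has a contracting homotopy $h$ of norm at most $p$.

Write $A_i=1+a_i+b_i$, with $a_i$ over $R_k$ and $b_i$ over $N$. Put $\beta=\max|b_i|_m$. Projecting the relation $A_ig_i(A_j)=A_jg_j(A_i)$ to $N$ gives $|db|_m\le\delta\beta$. For $x=hb$ it follows that
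$$|x|_m\le p\beta,\qquad |b-dx|_m\le p\delta\beta.$$
Changing the basis by $1-x$ replaces $A_i$ by $A_i'=(1-x)^{-1}A_i(1-g_ix)$, and
$$|A_i'-1-a_i|_m\le p^2\delta\beta\le\beta/p.$$
Iteration converges to a basis in which every $A_i$ has entries in $R_k$ and $|A_i-1|_m\le\delta$.

Let $E$ be the $R_k$-span of this basis. On $\bar E$, the operator $g_i-1$ has norm at most $\delta$. So $\nabla_i=\log g_i$ converges for $m\gg0$. These operators commute. The formula $\nabla_i=\lim_j(g_i^{p^j}-1)/p^j$ gives the Leibniz rule for the chart $U_k$. Thus $E$ is a small $t$-connection on $U_k$, and $M(E)=V(U_\infty)$. ∎

## 4. Parallel transport at classical points

Suppose first that $n$ is finite. The exponential extends to a homomorphism $B\to B^\times$: the element $\operatorname{Exp}(b)$ is the unique lift of $\operatorname{Exp}(\bar b)$ whose logarithm is $b$.

Let $x$ be a classical point off $D$. Let $L_x$ be the set of $\widetilde B$-points of $\mathcal X$ above $x$. Formal coordinates $z_1,\dots,z_d$ at $x$ identify $L_x$ with $B^d$, by $w=s(z)/t$.

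Let $\mathcal F_x$ be the ring of functions $L_x\to B$ spanned by
$$P(w)\operatorname{Exp}(-b\cdot w),\qquad P\in B[w],\quad b\in B^d.$$
A change of coordinates acts on $w$ by a polynomial map that is affine modulo $t$. For a polynomial $Q$, the function $\operatorname{Exp}(tQ(w))$ is a polynomial. Hence $\mathcal F_x$ does not depend on the coordinates. For the same reason, these rings are preserved by pullback along morphisms of deformations.

Differentiation along $\mathbb Q_p$-lines defines the operators $\partial/\partial w_i$ on $\mathcal F_x$. Their generalized eigenspaces grade $\mathcal F_x$ by the covectors $\bar b\in T_x^*X$. Their common kernel is $B$.

The map $f(z)\mapsto f(tw)$ intertwines $t\,\partial/\partial z_i$ with $\partial/\partial w_i$. So, if $\widehat E$ is the completion of $E$ at $x$, the module $\widehat E\otimes_{B[[z]]}\mathcal F_x$ has an ordinary flat connection. It is independent of coordinates by the chain rule. Define
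$$V_x(E)=(\widehat E\otimes_{B[[z]]}\mathcal F_x)^{\nabla=0}.$$

The components $\nabla_i$ in the coordinates $z$ act on the finite length modules $\widehat E/(t,z)^k$. Their generalized eigenspaces give a decomposition
$$\widehat E=\bigoplus_\xi\widehat E_\xi,$$
indexed by the spectrum above $x$. The summands are $B[[z]]$-submodules, by the Leibniz rule and the nilpotence of $t\,\partial/\partial z_i$. On $\widehat E_\xi$, put
$$\operatorname{Exp}(w\cdot\nabla)=\operatorname{Exp}(w\cdot b)\exp\big(w\cdot(\nabla-b)\big),$$
where $b\in B^d$ is any lift of $\xi$.

**Lemma 4.1.** *For every $s\in L_x$, evaluation $\mathrm{ev}_s:V_x(E)\to s^*E$ is an isomorphism. It matches the grading of $V_x(E)$ with the decomposition $\bigoplus s^*\widehat E_\xi$. The graded module $V_x(E)$ is compatible with tensor products and pullback. If $w(s')-w(s)=a$, then $P_{s,s'}=\mathrm{ev}_s\mathrm{ev}_{s'}^{-1}$ satisfies*
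$$P_{s,s'}\big(s'(\varphi)\big)=s\big(\operatorname{Exp}(a\cdot\nabla)\varphi\big).\tag{4.1}$$

*Proof.* Centre the coordinates at $s$, and put $\tau(\varphi)(w)=s(\operatorname{Exp}(w\cdot\nabla)\varphi)$. This lies in $s^*E\otimes_B\mathcal F_x$, and
$$\tau(f\varphi)=f(tw)\tau(\varphi),\qquad \tau(\nabla_i\varphi)=\partial\tau(\varphi)/\partial w_i.$$
So $\tau$ extends to a horizontal map $\widehat E\otimes\mathcal F_x\to s^*E\otimes\mathcal F_x$. Modulo $t$ it is $\operatorname{Exp}(w\cdot\theta)$, so it is an isomorphism. All the assertions follow from this trivialization. ∎

In a chart we take $z_i=\log(T_i/s(T_i))$, so that $s'=s+a$ in the notation of §2.3. We need two cases of (4.1).

If $|\bar a_i\xi_i|<|q|$ for all $i$ and all $\xi$ in the spectrum above $x$, then
$$P_{s,s+a}\big((s+a)(\varphi)\big)=\sum_k\frac{a^k}{k!}\,s(\nabla^k\varphi).\tag{4.2}$$

If $E$ has rank one and $\nabla_ie=\lambda_ie$, then in the basis $e$,
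$$P_{s,s+a}=\operatorname{Exp}\Big(\int_0^1\sum_ia_i\,(s+\sigma a)(\lambda_i)\,d\sigma\Big).\tag{4.3}$$
Indeed, along the line $s+\sigma a$ both sides are exponential polynomials that solve the same differential equation with the same initial value.

For $n=\dagger$, define $V_x(E)=\varprojlim_kV_x(E/t^k)$. The preceding statements then hold over $\widehat B$.

The following is a version of the classical splitting lemma of Hukuhara and Sibuya.

**Lemma 4.2.** *Let $Z\subset T^*U$ be a closed subspace containing the spectrum of $E$, with $\pi:Z\to U$ finite. Then $\mathcal A_Z=\pi_*\mathbb Z$ acts naturally on $E$ by horizontal endomorphisms. On $\widehat E_\xi$, a locally constant function acts by its value at $\xi$.*

*Proof.* The last condition determines the action, so we may work locally. Let $Z=Z_1\sqcup Z_2$. Lift the resulting decomposition of $\bar E$ to a decomposition $E=E_1\oplus E_2$ into free modules. Write
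$$\nabla_i=\begin{pmatrix}\nabla_i^{1}&b_i\\c_i&\nabla_i^{2}\end{pmatrix},\qquad \bar b_i=\bar c_i=0.$$
The graph of $f:E_1\to E_2$ is horizontal exactly when all the expressions
$$\Phi_i(f)=c_i+\nabla_i^2f-f\nabla_i^1-fb_if$$
vanish.

Modulo $t$, the $\Phi_i$ are the commuting $\bar R$-linear operators $f\mapsto\theta_if-f\theta_i$. The two spectra are disjoint, so these operators generate the unit ideal in the commutative $\bar R$-algebra that they generate. Choose $R$-linear operators $h_i$ with $\sum\bar h_i\bar\Phi_i=1$.

All coefficients of $\Psi(f)=f-\sum h_i\Phi_i(f)$ vanish modulo $t$. So $\Psi$ is a contraction of the unit ball for $m\gg0$, and it has a fixed point $f$.

In the completion at a classical point off $D$, the fixed point of $\Psi$ is unique by $t$-adic separatedness. But $\bigoplus_{\xi\in Z_1}\widehat E_\xi$ is a horizontal graph there, so it gives a fixed point. It is therefore the completed graph of $f$. Hence every $\Phi_i(f)$ vanishes. The same construction for $Z_2$ gives the complementary summand. ∎

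## 5. Gauges

A *spectral cover* of $U\in X_{\text{két}}$ is a finite map $\pi:Z\to U$ together with a $U$-morphism $\xi:Z\to T^*U$. Put
$$\mathcal Q_Z=\pi_*\big(\mathcal O_Z/(C+q\mathfrak m\mathcal O_Z^+)\big),$$
where $C$ denotes the constant sheaf.

Pairing with $\xi$ defines an additive map $\Theta\otimes\widehat{\mathcal O}\to\nu^{-1}\mathcal Q_Z$. Indeed, the pairing $\Theta\to\mathcal Q_Z$ locally kills a lattice, so it extends by (F1).

**Definition.** A *gauge* on $Z$ is a map of sheaves $F:\mathcal L\to\nu^{-1}\mathcal Q_Z$ over $U$ such that
$$F(s')-F(s)=\langle\xi,\overline{s'-s}\rangle.$$

Locally, a gauge is determined by its value at one lift, and that value is arbitrary. So gauges form a torsor under $\nu^{-1}\mathcal Q_Z$. They depend only on the deformation modulo $t^2$.

Suppose $U$ lies over a chart with coordinates $T$, and $Z$ is small for $T$. Then there is a *standard gauge* $F^T$ with $F^T(s_T)=0$. It descends from the root tower because the Galois translates of $s_T$ differ from $s_T$ by vectors in $\mathbb Z_p^d$, and these pair to zero. Replacing $T$ by $T^{1/k}$ does not change $F^T$.

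**Proposition 5.1.** *Every spectral cover of the proper space $X$ has exactly one gauge.*

*Proof.* By (F1) and (F2), it suffices to prove that $R\Gamma(Z_{\text{két}},\mathcal H)=0$ for $\mathcal H=\mathcal O/(C+q\mathfrak m\mathcal O^+)$.

First use the étale topology. Tensoring (F3) with the flat module $\mathfrak m$ turns the almost isomorphism into an isomorphism
$$R\Gamma(Z_{\text{ét}},\mathfrak m/p\mathfrak m)\simeq R\Gamma(Z_{\text{ét}},\mathfrak m\mathcal O^+/p\mathfrak m\mathcal O^+).$$
Successive extensions and a filtered colimit give
$$R\Gamma(Z_{\text{ét}},C/q\mathfrak m)\simeq R\Gamma(Z_{\text{ét}},\mathcal O/q\mathfrak m\mathcal O^+).$$
The underlying map of sheaves is injective with cokernel $\mathcal H$. So $R\Gamma(Z_{\text{ét}},\mathcal H)=0$ for every proper $Z$.

In either topology, the stalk of $\mathcal H$ over a geometric point $\operatorname{Spa}(C',C'^+)$ is $C'/(C+q\mathfrak mC'^+)$. Hence $\mathcal H$ is compatible with $\kappa^{-1}$ and with restriction to closed subspaces. By (F2), each $R^i\kappa_*\mathcal H$ is a sum of the corresponding sheaves on the proper spaces $Z_I$. These have no cohomology, and the Leray spectral sequence finishes the proof. ∎

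## 6. The equivalence

### 6.1. Construction

Let $Z\subset T^*U$ be closed and finite over $U$, and let $F$ be a gauge on $Z$. Let $E$ have spectrum in $Z$. Consider the sheaf
$$\mathcal G(E)(S)=\prod_{y\in S^\circ}V_y(E),$$
where $V_y$ means $V_x$ for the image $x$ of $y$.

A *frame* on $S$ is a pair $(s,u)$, where $s$ is a lift and $u$ is a section of $\nu^{-1}\pi_*(1+\mathfrak m\mathcal O_Z^+)$ whose logarithm represents $F(s)$. Frames exist locally, because $\log:1+\mathfrak m\mathcal O^+\to\mathcal O$ is étale locally surjective and $\pi_*$ is exact.

For any principal unit $u$, define a function on classical points by
$$\zeta_u=u/\operatorname{Exp}(\log u)\in\mu_{p^\infty}.$$
It is multiplicative in $u$, and it is usually not locally constant for the étale topology. However, since $\operatorname{Exp}=\exp$ on $q\mathcal O_C$,
$$\log u\in C+q\mathfrak m\mathcal O^+\quad\Longrightarrow\quad\zeta_u\text{ is locally constant}.\tag{6.1}$$

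Roots of unity lift uniquely to $B$. So $\zeta_u$ acts on each $V_y(E)$ through its grading. A frame therefore defines a map of sheaves
$$\iota_{s,u}:s^*E\to\mathcal G(E)|_S,\qquad e\mapsto\big(\zeta_u\cdot\mathrm{ev}_{s(y)}^{-1}e(y)\big)_y .$$
It is injective by (2.2).

**Proposition 6.1.** *The image of $\iota_{s,u}$ does not depend on the frame.*

*Proof.* Let $(s',u')$ be another frame. We work locally on $S$, over a chart, and write $s'=s+a$. By symmetry, it suffices to show that the pointwise maps
$$\zeta_{u'/u}\cdot P_{s(y),s'(y)},\qquad y\in S^\circ,\tag{6.2}$$
come from a $\mathbb B(S)$-linear map $s'^*E\to s^*E$.

*Step 1: splitting the spectrum.* Let $\varepsilon>0$. Étale locally on $U$, the space $Z$ is a disjoint union of pieces, on each of which $|\xi_i-\omega_i|\le\varepsilon$ for some functions $\omega_i$ on $U$.

To see this, note that over a strict henselization the finite algebra of $Z$ is a product of local algebras with trivial residue extensions. On each factor, choose $\omega_i$ with the same residue as $\xi_i$. The decomposition spreads out to a neighbourhood. So do the inequalities, because a finite map is closed.

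By Lemma 4.2 we may treat one piece at a time, and assume that $E$ is free of rank $r>0$. Let $\lambda_i$ be $1/r$ times the trace of the matrix of $\nabla_i$. Taking the trace of the curvature shows that the $\lambda_i$ define an integrable rank one object $\Lambda$. Write $E=\Lambda\otimes E'$.

On $Z$ we have $|\xi_i-\bar\lambda_i|\le\varepsilon/|r|$. We choose $\varepsilon$ at the outset so small that
$$\max_i|\bar a_i|\cdot\max_i\sup_Z|\xi_i-\bar\lambda_i|<|q|.\tag{6.3}$$

*Step 2: the factor $E'$.* By (3.1) and (6.3), the series $\sum a^ks(\nabla^k\varphi)/k!$ converges for every $\varphi\in E'(U)$. It defines a linear map $P':s'^*E'\to s^*E'$. By (4.2), its value at each $y$ is the parallel transport of $E'$.

*Step 3: the factor $\Lambda$.* By (2.3), the integral in (4.3) defines an element $G\in\mathbb B(S)$ with $\bar G=\sum\bar a_i\bar\lambda_i$. The transport of $\Lambda$ at $y$ is $\operatorname{Exp}(G(y))$.

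Locally on $S$, choose a principal unit $\bar v$, defined at finite level, with $|\log\bar v-\bar G|<|q|$. Lift it to $v\in\mathbb B(S)$. By (2.1), the element $g=v\exp(G-\log v)$ is defined in $\mathbb B(S)$. It satisfies
$$g(y)=\zeta_{\bar v}(y)\operatorname{Exp}(G(y)).$$

*Step 4: the roots of unity cancel.* By the definition of a gauge and (6.3), we have in $\nu^{-1}\mathcal Q_Z$
$$\log(u'/u)=\sum\bar a_i\xi_i=\bar G=\log\bar v .$$
By (6.1), the function $\eta=\zeta_{u'/(u\bar v)}$ is locally constant on the spectral cover. By Lemma 4.2 it acts on $E$ as an endomorphism. The system (6.2) is therefore induced by $\eta\,g\,P'$. ∎

The images of the $\iota_{s,u}$ glue to a subsheaf
$$\mathbb V_F(E)\subset\mathcal G(E).$$
It is locally free of the same rank as $E$, and it is functorial in $E$. It does not change if we restrict $F$ to a smaller $Z$ that still contains the spectrum.

For $U=X$, we use the unique gauge and write $\mathbb V(E)$. By uniqueness, this does not depend on $Z$.

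### 6.2. Full faithfulness

**Lemma 6.2.**

(a) *On a chart where $Z$ is small and $E$ is free, $\mathbb V_{F^T}(E)(U_\infty)=M(E)$ equivariantly.*

(b) *Any two gauges on $Z$ give functors that are locally isomorphic on $U_{\text{két}}$.*

(c) *Every functor $\mathbb V_F$ is fully faithful.*

*Proof.* (a) The pair $(s_T,1)$ is a frame. We have $\gamma_i\circ s_T=s_T+e_i$, where $e_i$ is the $i$-th basis vector. By (4.2), $\gamma_i$ acts on $E(U)$ by $\exp(\nabla_i)$.

(b) Locally, $F'-F$ is represented by $\log v$ for a principal unit $v$ on $Z$. Multiplication by $\zeta_v$ carries $\iota_{s,u}$ to $\iota_{s,uv}$. So it carries $\mathbb V_F(E)$ to $\mathbb V_{F'}(E)$.

(c) The assertion is local. By (b), we may assume that we are in the situation of (a). The internal Hom of two small objects is small. Now apply Lemma 3.2, and Lemma 3.1 in degree zero. ∎

### 6.3. Essential surjectivity

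Let $V\in\mathrm{Loc}$. By Proposition 3.3 and Lemmas 3.2 and 6.2(a), finitely many charts $(U,T)$ cover $X$, with
$$V|_U\simeq\mathbb V_{F^T}(E_U).$$

Take two of them, $(U,T)$ and $(U',T')$. After extracting roots of both systems of coordinates, the union of the two spectra on the overlap is small for both. Both standard gauges are then defined on this union. By Lemma 6.2(b) and (c), the objects $E_U$ and $E_{U'}$ are locally isomorphic on the overlap.

Hence the coefficients of the characteristic polynomials of their Higgs fields glue to sections $c_j\in H^0(X,\operatorname{Sym}^j\bar\Omega)$. The equation
$$\xi^r+c_1\xi^{r-1}+\dots+c_r=0\quad\text{in }\operatorname{Sym}^r\bar\Omega$$
defines a closed subspace $Z\subset T^*X$. It is finite over $X$ and contains all the local spectra.

Let $F$ be its gauge. By Lemma 6.2(b), $V$ lies locally in the essential image of $\mathbb V_F$. By Lemma 6.2(c), the gluing data of $V$ give gluing data for the local $t$-connections. The glued object $E$ satisfies $\mathbb V(E)\simeq V$.

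### 6.4. Proof of Theorem A(1)

Compatibility with change of coefficients is built into the construction. Exactness of a complex of vector bundles can be tested on its fibres at classical points. So the local description $\mathbb V(E)\simeq s^*E$ gives exactness in both directions.

**Tensor products.** Let $E_1,E_2$ have spectra in $Z_1,Z_2$. Let $Z_3$ be the image of $Z_1\times_XZ_2$ under addition. Choose frames $(s,u_j)$ for the three covers, with the same lift $s$.

On $Z_1\times_XZ_2$, the pullbacks of $F_3$ and of $F_1+F_2$ are gauges for the same form. They agree by Proposition 5.1. So $\zeta_{u_3}/(\zeta_{u_1}\zeta_{u_2})$ is locally constant, by (6.1).

By (F2), $\mathcal A_{Z_1\times_XZ_2}=\mathcal A_{Z_1}\otimes\mathcal A_{Z_2}$. Hence this function acts as an automorphism of $E_1\otimes E_2$. Therefore $\mathbb V(E_1)\otimes\mathbb V(E_2)$ and $\mathbb V(E_1\otimes E_2)$ are the same subsheaf of $\mathcal G(E_1\otimes E_2)$. The tensor constraints are inherited from $V_x$. Since $\mathbb V(\mathcal R)=\mathbb B$, duals are preserved as well.

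**Pullback.** Let $f:\mathcal X'\to\mathcal X$ be a morphism of deformed pairs, and put $Z'=X'\times_XZ$. For $S\in X'_{\text{prokét}}$, define lifts of $S\to X$, gauges on $Z'$ and frames exactly as before.

The proofs of Propositions 5.1 and 6.1 apply unchanged, since $Z'$ is proper and $\mathcal A_{Z'}=f^{-1}\mathcal A_Z$. By uniqueness of the gauge, frames pulled back from $X$ are frames in this sense. So are frames on $X'$ composed with $f$. The first kind defines $f^*\mathbb V(E)$ inside $\mathcal G(f^*E)$, and the second defines $\mathbb V(f^*E)$. Proposition 6.1 identifies them. ∎

## 7. Cohomology

We prove Theorem A(2). Only the part of the spectrum near the zero section contributes, and there the Taylor series converge.

### 7.1. Localizing at the zero section

Enlarge $Z$ so that it contains the zero section. Restriction to that section gives a ring map $\mathcal A_Z\to\mathbb Z$. For a complex $M$ of $\mathcal A_Z$-modules, put $M_0=M\otimes_{\mathcal A_Z}\mathbb Z$.

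Fix a geometric point $\bar x$ of $X_{\text{két}}$. Let $e\in\mathcal A_{Z,\bar x}$ be the characteristic function of $0\in Z_{\bar x}$. Then $(M_0)_{\bar x}=eM_{\bar x}$, so $M\mapsto M_0$ is exact.

Near $\bar x$ we have $E=eE\oplus(1-e)E$, and the spectrum of the second summand misses the zero section. Its de Rham complex is exact modulo $t$, hence exact by Lemma 2.1. By Lemmas 3.1, 3.2 and 6.2, the complex $R\nu_*\mathbb V((1-e)E)$ vanishes there too. Thus
$$\mathrm{DR}(E)\simeq\mathrm{DR}(E)_0,\qquad R\nu_*\mathbb V(E)\simeq(R\nu_*\mathbb V(E))_0.\tag{7.1}$$

### 7.2. A period sheaf

Fix a finite cover of $X$ by charts. Choose a locally free $\mathcal O^+$-lattice $\Theta^+\subset\Theta$, which exists by flattening [BL]. Rescale it so that it contains the vector fields $\partial_i$ of these charts. By quasi-compactness, we may also assume that $\Theta^+\otimes\widehat{\mathcal O}^+$ contains the differences $\overline{s_T-s_{T'}}$ on all products $U_\infty\times_XU'_\infty$, including those with $U=U'$.

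Call a lift *bounded* if its difference from these standard lifts lies in $\Theta^+\otimes\widehat{\mathcal O}^+$. Locally, the bounded lifts are the $s+Jw$ with $\bar w$ integral. Here $s$ is one bounded lift, and $J$ lifts a basis of $\Theta^+$.

Let $\mathcal P$ be the sheaf of overconvergent functions on this bundle of balls:
$$\mathcal P(S)=\Big\{\sum b_kw^k:\ |b_k|_m\rho^{|k|}\to0\text{ for some }m\text{ and some }\rho>1\Big\},\qquad b_k\in\mathbb B(S).$$
By (2.4), changes of parameter are affine and integral modulo $t$. They preserve this ring by (2.1).

Formula (2.3) makes $\mathcal P$ an $\mathcal R$-algebra. Differentiation in $a=Jw$ gives a connection extending $t\,d$. Termwise integration converges after decreasing $\rho$, so $\mathbb B\to\mathcal P\otimes\Omega^\bullet$ is a resolution, already on sections over such $S$.

Sections of $\mathbb V(E)$ and of $(E\otimes\mathcal P)^{\nabla=0}$ both define functions on the pairs $(y,s)$, where $y\in S^\circ$ and $s$ is a bounded lift of $y$. These functions take values in $s^*E\otimes\widehat B$ and determine the sections. Let $W$ be the intersection of the two sheaves inside the sheaf of all such functions. We obtain natural $\mathcal A_Z$-linear maps
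$$\mathrm{DR}(E)\longrightarrow R\nu_*(E\otimes\mathcal P\otimes\Omega^\bullet)\longleftarrow R\nu_*W\longrightarrow R\nu_*\mathbb V(E).\tag{7.2}$$

We claim that all three become isomorphisms after applying $(-)_0$. To check this at $\bar x$, replace $E$ by $eE$ and $Z$ by its corresponding piece. We use neighbourhoods $U$ that are étale over root covers of one of the fixed charts. Then $s_T$ is bounded and $\partial_i\in\Theta^+$.

### 7.3. The last two maps

The fibre $Z_{\bar x}$ is now the single point $0$. By shrinking $U$, we can make $\xi$ as small as we wish on $Z$.

The stalk of $\mathcal Q_Z$ at $\bar x$ equals the corresponding stalk for the zero section. Both $F$ and $F^T$ vanish on the zero section; for $F$ this follows from Proposition 5.1. So after shrinking $U$ again, $F=F^T$.

By (3.1), the series $\exp(a\cdot\nabla)\varphi=\sum a^ks_T(\nabla^k\varphi)/k!$ now has coefficients in $\mathcal P$. Over $U_\infty$ it gives a horizontal map
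$$E\otimes\mathcal P\xrightarrow{\ \sim\ }s_T^*E\otimes_{\mathbb B}\mathcal P.\tag{7.3}$$
This map is invertible because it is invertible modulo $t$. By (4.2), it is parallel transport at every classical point. Hence
$$W=\mathbb V(E)=(E\otimes\mathcal P)^{\nabla=0},$$
and $E\otimes\mathcal P\otimes\Omega^\bullet$ resolves this sheaf. So the last two maps in (7.2) are isomorphisms.

### 7.4. The first map

By (7.3) and Lemma 3.2, the target of the first map on $U$ is computed by
$$\mathrm{Kos}\big(M(E)\otimes\mathcal P(U_\infty)\otimes\Omega^\bullet\big).$$
The inclusion of $\mathrm{Kos}(M(E))$ into this complex is a quasi-isomorphism. Here $\gamma_i$ acts on $M(E)$ and translates $a_i$ by $-1$.

This inclusion has an explicit left inverse. In one variable it is
$$f\mapsto f(0)\ \text{ in degree }0,\qquad (f_1,\,f_2\,da)\mapsto f_1(0)+\gamma\!\int_{-1}^0f_2\,da\ \text{ in degree }1,$$
and zero in degree $2$. It is a chain map because
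$$\big(\gamma(f(-1))-f(0)\big)+\gamma\big(f(0)-f(-1)\big)=(\gamma-1)f(0).$$
In $d$ variables, apply it successively in each variable. The integrals converge because our ball contains the unit polydisc in $a$, and the functions are overconvergent.

Since $e^{\nabla_i}\int_{-1}^0e^{a\nabla_i}da=(e^{\nabla_i}-1)/\nabla_i$, the composite from $\mathrm{DR}(E)(U)$ is exactly the quasi-isomorphism of Lemma 3.1. This proves the claim.

Together, (7.1) and (7.2) give $\mathrm{DR}(E)\simeq R\nu_*\mathbb V(E)$. The construction is compatible with enlarging $Z$ and the bundle of balls. So the isomorphism is natural and independent of these choices. As $n$ varies, (7.2) is a diagram of inverse systems, and its derived limit gives the case $n=\infty$. Theorem A is proved. ∎

## 8. Local systems: proofs of Theorems B and C

By [DLLZ1, Corollary 6.3.4], a $\mathbb Z_p$-local system $L$ on $X\setminus D$ extends to $X_{\text{két}}$ with the same cohomology. We keep the name $L$ for the extension. For every $n$,
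$$H^i(X_{\text{prokét}},L)\otimes B_n\simeq H^i(X_{\text{prokét}},L\otimes\mathbb B_n).\tag{8.1}$$

For $n=1$, this is the logarithmic primitive comparison theorem [DLLZ1, Theorem 6.2.1], after passing to the limit and inverting $p$.

For finite $n$ and for $\dagger$, choose a hypercover by log affinoid perfectoids on which $L$ is trivial. It computes the right side by a complex of families. Choose cocycles representing the images of a basis of $H^*(X_{\text{prokét}},L)[1/p]$. The resulting map of complexes has a cone that is exact modulo $t$, hence exact by Lemma 2.1. The case $n=\infty$ follows by taking the limit.

**Proof of Theorem C.** Put $E_L=\mathbb V^{-1}(L\otimes\mathbb B_\dagger)$. It is given by finitely many matrices on a finite cover, so by §2.3 it is defined on some $\mathcal X_m$. By Theorem A(1), its completion is $\mathbb V^{-1}(L\otimes\mathbb B_\infty)$. The cohomology statement follows from Theorem A(2), from (8.1), and from the description of $X_{\text{két}}$ as a limit in §2.3. ∎

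**Proof of Theorem B.** By Nagata and Hironaka, write $Y=X_0\setminus D_0$, with $X_0/K$ smooth and proper and $D_0$ a strict normal crossings divisor. Let $(X,D)$ be the associated analytic pair over $C$, with its canonical deformation.

A $\mathbb Q_p$-local system $L$ on $Y_C$ has a lattice, and its algebraic and analytic cohomology agree [Hu, §3.8]. Put $E=\mathbb V^{-1}(L\otimes\mathbb B_\infty)$, and let $\kappa:X_{\text{két}}\to X_{\text{ét}}$ be the projection.

*Step 1: algebraization.* Étale locally, $E$ is an equivariant bundle on a root cover, with a basis $e_j$ of eigenvectors for the finite inertia group. Indeed, we can choose such a basis modulo $t$ and lift it successively, by averaging. Thus $\kappa_*E$ has a basis
$$T^{\alpha_j}e_j,\qquad\alpha_j\in(\mathbb Q\cap[0,1))^d,\tag{8.2}$$
and the higher direct images of each $E/t^n$ vanish.

By rigid GAGA, $\kappa_*\bar E$ is algebraic. So are its successive deformations, since GAGA identifies the cohomology groups that control them. Grothendieck's existence theorem then gives a vector bundle $\mathcal E$ on $X_{0,B_{\rm dR}^+}$. The $t$-connection algebraizes too, since it is a linear map on first jets. Define
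$$\mathrm{RH}(L)=\big(\mathcal E[1/t],\,t^{-1}\nabla\big)\big|_{Y_{B_{\rm dR}}}.$$
This connection is regular, because it has a logarithmic extension.

The functor is exact and preserves ranks. By (8.2), the comparison maps of $\kappa_*$ with tensor products and pullbacks are invertible up to bounded powers of the boundary equations. They therefore become isomorphisms on $Y_{B_{\rm dR}}$. Theorem A(1) now gives the tensor structure and compatibility with pullback. In particular, $\mathrm{RH}$ does not depend on the compactification.

*Step 2: residues.* Fix a component of $D$. The characteristic polynomial of the residue of $\mathcal E$ along it is constant, by properness. So we may compute it at one $B_{\rm dR}^+$-point.

Choose a chart, on a root cover, in which this component is $T_1=0$ and $\mathbb V(E)(U_\infty)\simeq M(E)$. The choice can be made independently of $n$, because gauges depend only on the deformation modulo $t^2$. Take a $C$-point $y$ of $U_\infty$ with $T_1(y)=0$. It is fixed by $\gamma_1$.

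On the fibre of $M(E)$ at $y$, the operator $\gamma_1$ acts as the exponential of the residue of $\nabla_1$. This fibre is also $L_y\otimes B_{\rm dR}^+$, where $\gamma_1$ acts through local monodromy. So the residue is the logarithm of a $\mathbb Q_p$-linear operator. Its eigenvalues lie in $\overline{\mathbb Q}_p\subset B_{\rm dR}^+$.

Now order the basis (8.2) by the exponent of $T_1$. The residue of $\mathcal E$ is then block triangular. Its diagonal blocks are those of the residue on the root cover, divided by the ramification index and shifted by $t\alpha$, where $\alpha$ is that exponent. Hence every residue eigenvalue of $t^{-1}\nabla$ has the form
$$\alpha+\mu/t,\qquad\alpha\in\mathbb Q\cap[0,1),\quad\mu\in\overline{\mathbb Q}_p.$$
None of these is a positive integer.

*Step 3: cohomology.* Theorem A(2), the isomorphism (8.1), GAGA and the theorem on formal functions give
$$H^i_{\text{ét}}(Y_C,L)\otimes B_{\rm dR}^+\simeq H^i\big(X_{0,B_{\rm dR}^+},\mathrm{DR}(\mathcal E)\big).$$
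After inverting $t$ and rescaling degree $j$ by $t^{-j}$, the complex on the right is the logarithmic de Rham complex of $t^{-1}\nabla$.

When no residue eigenvalue is a positive integer, the logarithmic complex computes the de Rham cohomology of the complement [De, II.3]. By Step 2 this applies, and it gives the comparison isomorphism. The statement about morphisms is the case $i=0$ for $L^\vee\otimes L'$. ∎
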